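\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,geometry}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fk}{\mathfrak{k}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fz}{\mathfrak{z}}
\newcommand{\cc}{\mathbf{c}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\re}{Re}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\title[Brunn--Minkowski inequality for symmetric spaces]{A sharp Brunn--Minkowski inequality for symmetric spaces of nonpositive curvature}
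\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X=G/K$ be a simply connected symmetric space of nonpositive curvature with base point $o$ and vector-valued distance $\kappa$. We prove the sharp Brunn--Minkowski inequality
\[
|A_1|\,|A_2|\le\big|K\exp\big(\tfrac12\kappa(A_2,A_1)\big)o\big|^2
\]
for all compact sets $A_1,A_2\subset X$, together with its Pr\'ekopa--Leindler form. There is no restriction on the rank or on the size of the sets. For every connected noncompact semisimple Lie group with finite center, we deduce the exact minimum of the Haar measure of $KPQK$ over compact sets $P,Q$ of equal prescribed measure, and we classify the minimizers. The proof decomposes $X$ into maximal flats by optimal transport and uses a Blaschke--Santal\'o inequality on the Furstenberg boundary.
\end{abstract}

\subjclass[2020]{53C35, 52A40, 22E30, 49Q22}
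\keywords{Brunn--Minkowski inequality; symmetric space; product set; intertwining operator; optimal transport}

\maketitle

\section{Introduction}
The subject of this paper is the Brunn--Minkowski inequality
\begin{equation}\label{bm}
|A_1|\,|A_2|\le\big|\tfrac12(A_1-A_2)\big|^2,\qquad A_1,A_2\subset\R^n\ \text{compact},
\end{equation}
and the form it takes when $\R^n$ is replaced by a symmetric space $X=G/K$ of nonpositive curvature. Inequality \eqref{bm} says that large sets have many differences, and it is attained by a convex body and its reflection (see \cite{G}). In $G/K$, the difference of two points $g_1K$ and $g_2K$ is the double coset $Kg_2^{-1}g_1K$. The question is therefore how few double cosets can be formed from two sets of given volume.

This is an instance of the problem of finding the least measure of a product set $PQ$ in a locally compact group, which goes back to Henstock and Macbeath \cite{HM}; see also \cite{Ke,M}. For a connected semisimple Lie group with finite center, Jing, Tran and Zhang \cite{JTZ} proved that
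\begin{equation}\label{jtz}
|PQ|^{1/n}\ge|P|^{1/n}+|Q|^{1/n},\qquad n=\dim G/K.
\end{equation}
Thin tubes around $K$ show that the exponent is optimal. However, \eqref{jtz} does not see the curvature of $G/K$, and it does not determine the minimum for sets of a fixed measure.

On the geometric side, Schmidt \cite{Sc} obtained sharp inequalities of Brunn--Minkowski type in spaces of constant curvature, including the isodiametric inequality. We refer to B\"or\"oczky and Sagmeister \cite{BS1,BS2} for modern proofs and stability. These proofs use reflections in hyperplanes, which do not exist in irreducible symmetric spaces of nonconstant curvature. The Riemannian inequality of Cordero-Erausquin, McCann and Schmuckenschl\"ager \cite{CMS} holds on general manifolds, but it concerns midpoints instead of differences. For recent work on the related isoperimetric problem in rank one, see Kalaj \cite{Ka}.

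Our aim is to prove an analogue of \eqref{bm} which is sharp for sets of every size, in every rank. As far as we know, no such inequality has appeared for irreducible spaces of higher rank.

We first fix the setting. Let $G=G_0\times\R^d$, where $d\ge0$ and $G_0$ is a connected noncompact semisimple Lie group with finite center. Let $K$ be a maximal compact subgroup, $X=G/K$ and $o=eK$. Every nonflat simply connected symmetric space of nonpositive curvature has this form. Let $\fg=\fk\oplus\fp$ be the Cartan decomposition, where $\fp$ contains the center $\fz=\R^d$. We choose a maximal abelian subspace $\fa\subset\fp$ and a closed Weyl chamber $\fa^+$. We write $W$ for the Weyl group, $\Sigma^+$ for the set of positive roots and $m_\alpha$ for their multiplicities. The symbol $|\cdot|$ denotes both the volume on $X$ and the Haar measure on $G$ which projects to it.

\begin{defn}
Let $x,y\in X$, $A_1,A_2\subset X$ and $C\subset\fa$.
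\begin{enumerate}[(i)]
\item The \emph{vector-valued distance} $\kappa(y,x)$ is the unique $H\in\fa^+$ such that $(y,x)=(go,ge^Ho)$ for some $g\in G$.
\item The \emph{distance set} is $\kappa(A_2,A_1)=\{\kappa(y,x):x\in A_1,\ y\in A_2\}$.
\item The \emph{$K$-invariant set over $C$} is $X_C=\{ke^Ho:k\in K,\ H\in C\}$.
\end{enumerate}
\end{defn}

The counterpart of \eqref{bm} reads as follows.

\begin{thm}\label{th1}
For all compact sets $A_1,A_2\subset X$,
\begin{equation}\label{main}
|A_1|\,|A_2|\le\big|X_{\frac12\kappa(A_2,A_1)}\big|^2.
\end{equation}
Equality holds for $A_1=X_C$ and $A_2=X_{-C}$ whenever $C\subset\fa$ is a $W$-invariant convex body.
\end{thm}

We next return to product sets. Assume $d=0$, and put for $t>0$
\[
\Lambda(H)=\sum_{\alpha\in\Sigma^+}m_\alpha\log\cosh\alpha(H),\qquad
C_t=\{H\in\fa:\Lambda(H)\le t\},\qquad G_t=Ke^{C_t}K.
\]
The measure $|G_t|$ increases continuously from $0$ to $\infty$.

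\begin{thm}\label{th2}
Let $d=0$, and let $P,Q\subset G$ be compact sets with $|P|\,|Q|=|G_t|^2$. Then
\begin{equation}\label{prod}
|KPQK|\ge|G_tG_t|=|Ke^{2C_t}K|.
\end{equation}
Equality holds if and only if $P=G_tg^{-1}$ and $Q=gG_t$ for some $g\in G$.
\end{thm}

\begin{rmk}
In particular, among compact sets $Q=QK$ of given measure, the left translates of $G_t$ are the only minimizers of $|Q^{-1}Q|$. In rank one they are the lifts of geodesic balls. In $SL_N(\R)$, the set $G_t$ consists of the matrices whose singular values satisfy
\[
\prod_{i<j}\frac12\Big(\frac{s_i}{s_j}+\frac{s_j}{s_i}\Big)\le e^t.
\]
\end{rmk}

\begin{rmk}
By \eqref{double} below, the ratio $|G_tG_t|/|G_t|$ is $2^n$ times the mean of $e^\Lambda$ over $G_t$. It is always larger than the value $2^n$ given by \eqref{jtz}, and it tends to infinity with $t$. On the other hand, \eqref{jtz} applies to $PQ$ itself. We do not determine the minimum of $|PQ|$ for sets without any invariance, nor that of $|KPQK|$ for prescribed $|P|\ne|Q|$.
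\end{rmk}

Theorem \ref{th1} is a special case of an inequality of Pr\'ekopa--Leindler type.

\begin{thm}\label{th3}
Let $f_1,f_2:X\to[0,\infty)$ and $\omega:\fa^+\to[0,\infty)$ be Borel functions such that
\begin{equation}\label{hyp}
f_1(x)f_2(y)\le\omega\big(\tfrac12\kappa(y,x)\big)^2\quad\text{for all }x,y\in X.
\end{equation}
Then
\begin{equation}\label{pl}
\int_Xf_1\,dx\int_Xf_2\,dx\le\Big(\int_X\omega(\kappa(o,x))\,dx\Big)^2.
\end{equation}
If $\omega$ is the restriction of a $W$-invariant log-concave function on $\fa$, then $f_1(x)=\omega(\kappa(o,x))$ and $f_2(y)=\omega(\kappa(y,o))$ satisfy \eqref{hyp} and give equality in \eqref{pl}.
\end{thm}

The classification in Theorem \ref{th2} rests on our last result, a rigidity statement for \eqref{main}.

\begin{thm}\label{th4}
Let $\|\cdot\|$ be a $W$-invariant norm on $\fa$ with closed unit ball $C$. Let $A_1,A_2\subset X$ be compact sets such that $\|\kappa(y,x)\|\le2$ for all $x\in A_1$ and $y\in A_2$. Then $|A_1|\,|A_2|\le|X_C|^2$, with equality if and only if $A_1=A_2=gX_C$ for some $g\in G$.
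\end{thm}

\begin{rmk}
The functions $\|\kappa(y,x)\|$ are the distances of the $G$-invariant reversible Finsler metrics on $X$ \cite{P}. Taking $A_1=A_2$, we see that for each of these metrics the balls are the only compact sets of largest volume for their diameter. For normed spaces and real hyperbolic spaces this is known from \cite{BP,BS1,Sc}. The corresponding statement can fail in Carnot groups \cite{R}.
\end{rmk}

Let us describe the method. We couple $f_1$ and $f_2$ so as to \emph{maximize} the mean of $\rho(\kappa(y,x))$, where $\rho=\frac12\sum m_\alpha\alpha$. This cost is one of the polyhedral Finsler distances studied by Kapovich and Leeb \cite{KL}. The coupling splits both functions along a family of maximal flats, and on each flat we apply the Euclidean Pr\'ekopa--Leindler inequality. The idea of localizing an inequality by optimal transport is taken from Klartag \cite{Kl}, who minimizes the distance and obtains geodesics.

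It then remains to show that our family of flats has no more total weight than the family of flats through one point. This follows from an inequality of Blaschke--Santal\'o type on the Furstenberg boundary, which we prove by applying the Phragm\'en--Lindel\"of principle to the intertwining operators of Knapp and Stein \cite{KS}, in the manner of Stein's interpolation theorem \cite{St}. Other complex-analytic and Fourier-analytic approaches to Santal\'o's inequality are due to Cordero-Erausquin \cite{C} and to Bianchi and Kelly \cite{BK}.

The sections are arranged in the following way. Section \ref{sec2} collects the properties of Busemann functions that we need. In Section \ref{sec3}, we prove the boundary inequality. In Section \ref{sec4}, we construct the decomposition into flats and prove Theorems \ref{th3} and \ref{th1}. Section \ref{sec5} treats extremal sets and contains the proofs of Theorems \ref{th4} and \ref{th2}. A determinant inequality and a regularity lemma are deferred to Appendices \ref{appA} and \ref{appB}.

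\section{Busemann functions on the Furstenberg boundary}\label{sec2}
In this section, we recall some standard facts, for which we refer to \cite{H1,H2,H3}. We then observe that a maximal flat is determined by a covector on the boundary.

\subsection{Basic identities}
Let $\theta$ be the Cartan involution, $\fn$ the sum of the positive root spaces, $N=\exp\fn$ and $\bar N=\exp\theta\fn$. Let $M$ be the centralizer of $\fa$ in $K$. The Furstenberg boundary is $\F=K/M=G/Me^{\fa}N$, with base point $\xi_0$ and $K$-invariant probability measure $\sigma$. Let $w_0\in K$ represent the longest element of $W$, and put $\eta_0=w_0\xi_0$. Then $w_0\eta_0=\xi_0$ and $w_0\rho=-\rho$. The pairs $(g\xi_0,g\eta_0)$ are called \emph{opposite}. The points opposite to a given point form an open set of full measure.

By the Iwasawa decomposition, the formula
\[
\beta(kne^ao,k\xi_0)=\rho(a),\qquad k\in K,\ n\in N,\ a\in\fa,
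\]
defines a real analytic function on $X\times\F$. It satisfies $\beta(o,\cdot)=0$ and
\begin{equation}\label{coc}
\beta(gx,g\xi)=\beta(x,\xi)+\beta(go,g\xi),\qquad
\beta(e^ao,\xi_0)=\rho(a)=-\beta(e^ao,\eta_0).
\end{equation}
The function $e^{2\beta}$ is the Poisson kernel. That is, for $g\in G$ acting on $(\F,\sigma)$,
\begin{equation}\label{poi}
\Jac g(\xi)=e^{-2\beta(go,g\xi)},\qquad
\int_\F\varphi(g\xi)\,d\sigma(\xi)=\int_\F\varphi\,e^{2\beta(go,\cdot)}\,d\sigma.
\end{equation}
Kostant's convexity theorem \cite{Ko2} gives $\beta(e^Ho,\xi)\le\rho(H)$ for $H\in\fa^+$. Hence
\begin{equation}\label{cost}
d_\rho(x,y):=\rho(\kappa(y,x))=\max_{\xi\in\F}\big(\beta(x,\xi)-\beta(y,\xi)\big).
\end{equation}
The function $d_\rho$ is symmetric, because $\kappa(x,y)=-w_0\kappa(y,x)$. It vanishes exactly when $\kappa(y,x)\in\fz$. We also recall the triangle inequality (see \cite{KLM,Ko2})
\begin{equation}\label{tri}
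\kappa(y,x)\in\conv W\big(\kappa(y,o)+\kappa(o,x)\big).
\end{equation}

Let $\langle\cdot,\cdot\rangle$ be the Killing form, and let $H_\rho\in\fa\cap[\fg,\fg]$ satisfy $\langle H_\rho,\cdot\rangle=\rho$ on $\fa$. Then $\alpha(H_\rho)>0$ for all $\alpha\in\Sigma^+$. For $Y\in\fg$ we have
\begin{equation}\label{grad}
\frac{d}{dt}\Big|_{t=0}\beta(e^{tY}o,\xi_0)=\langle H_\rho,Y\rangle,
\end{equation}
since both sides vanish on $\fk$ and $\fn$ and agree on $\fa$. Each $-\beta(\cdot,\xi)$ is a positive multiple of a Busemann function, so it is convex. By \eqref{grad} and $\Ad(w_0)H_\rho=-H_\rho$, the concave function $\beta(\cdot,\xi_0)+\beta(\cdot,\eta_0)$ has a critical point, hence a maximum, at $o$. Thus, for an opposite pair $(\xi,\eta)=(g\xi_0,g\eta_0)$ and every $a\in\fa$,
\begin{equation}\label{gam}
\Gamma(\xi,\eta):=\max_{x\in X}\big(\beta(x,\xi)+\beta(x,\eta)\big)=\beta(ge^ao,\xi)+\beta(ge^ao,\eta).
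\end{equation}
On the set of opposite pairs, $\Gamma$ is continuous, symmetric and nonnegative. Moreover, $\Gamma(\xi_0,\eta_0)=0$ and
\begin{equation}\label{gcoc}
\Gamma(g\xi,g\eta)=\Gamma(\xi,\eta)+\beta(go,g\xi)+\beta(go,g\eta).
\end{equation}

\subsection{Coordinates and maximal flats}
We equip $\fn$ with the inner product
\[
(U,V)=-\langle[H_\rho,U],\theta V\rangle.
\]
The root spaces are mutually orthogonal, so $D_a=\Ad(e^a)|_{\fn}$ is symmetric and positive definite for $a\in\fa$. Near $\xi_0$ and $\eta_0$ we use the charts
\[
\chi(V)=e^{\theta V}\xi_0,\qquad\chi'(V)=e^V\eta_0,\qquad V\in\fn.
\]
We normalize the Lebesgue measure $dV$ so that $\chi$ has Jacobian $1$ at $0$. The same is then true of $\chi'$. Indeed, the map $k\xi_0\mapsto k\eta_0$ preserves $\sigma$, and taking $k=\exp(V+\theta V)$ shows that its differential in these charts is the identity.

We identify $T_oX=\fg/\fk$ with $\fn\oplus\fa$, so that $\theta V$ is identified with $-V$. We normalize $da$ so that $dV\,da$ is the volume on $T_oX$. The differential at $0$ of $(V,b)\mapsto e^{-H}\exp(V+\theta V)e^{H+b}o$ is $(V,b)\mapsto((D_H^{-1}-D_H)V,b)$. Hence the formula for integration in polar coordinates becomes
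\begin{equation}\label{polar}
\int_X\omega(\kappa(o,x))\,dx=\int_{\fa^+}\omega\,\delta\,dH,\qquad
\delta(H)=\det(D_H-D_H^{-1})=\prod_{\alpha\in\Sigma^+}\big(2\sinh\alpha(H)\big)^{m_\alpha}.
\end{equation}
We write $d_\xi\beta$ for the differential of $\beta$ in its second variable.

\begin{lem}\label{flat}
For $n\in N$, $a\in\fa$ and $V\in\fn$,
\begin{equation}\label{dxi}
\frac{d}{dt}\Big|_{t=0}\beta(ne^ao,\chi(tV))=\langle H_\rho-\Ad(n)H_\rho,\theta V\rangle.
\end{equation}
For $n=e^U$ with $U$ small, this equals $-(U,V)+O(|U|^2|V|)$. Moreover, the following hold.
\begin{enumerate}[(i)]
\item If $k\in K$ and $\xi=k\xi_0$, then $d_\xi\beta(kne^ao,\xi)$ does not depend on $a$. As a function of $n$, it is a diffeomorphism from $N$ onto $T^*_\xi\F$.
\item If $g\xi_0=g'\xi_0=\xi$ and $d_\xi\beta(ge^ao,\xi)=d_\xi\beta(g'e^{a'}o,\xi)$, then $g'\in ge^{\fa}M$. In particular, $g'\eta_0=g\eta_0$.
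\end{enumerate}
\end{lem}

\begin{proof}
By \eqref{coc}, we have $\beta(x,e^{tY}\xi_0)=\beta(e^{-tY}x,\xi_0)-\beta(e^{-tY}o,\xi_0)$ and
\[
\beta(e^{-tY}ne^ao,\xi_0)=\rho(a)+\beta\big(\exp(-t\Ad(ne^a)^{-1}Y)o,\xi_0\big).
\]
Now \eqref{grad} with $Y=\theta V$ gives \eqref{dxi}. The expansion follows from $H_\rho-\Ad(e^U)H_\rho=[H_\rho,U]+O(|U|^2)$.

Since $H_\rho$ is regular, $n\mapsto H_\rho-\Ad(n)H_\rho$ is a bijection from $N$ onto $\fn$ \cite[Ch.~IX, \S1]{H1}. Its differential $U\mapsto\Ad(n)[H_\rho,U]$ is invertible, and the Killing form pairs $\fn$ and $\theta\fn$ nondegenerately. This proves (i). Every $g$ with $g\xi_0=k\xi_0$ lies in $kNe^\fa M$, so (ii) follows from (i).
\end{proof}

\section{A Blaschke--Santal\'o inequality on the boundary}\label{sec3}
The purpose of this section is to prove the following inequality.

\begin{prop}\label{sant}
Let $h_1,h_2$ be continuous real functions on $\F$ such that $h_1(\xi)+h_2(\eta)\le\Gamma(\xi,\eta)$ for all opposite pairs $(\xi,\eta)$. Then
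\[
\int_\F e^{2h_1}\,d\sigma\int_\F e^{2h_2}\,d\sigma\le1.
\]
\end{prop}

For $G=SL_2(\R)$, the boundary is the space of lines through the origin of $\R^2$, and $e^{-\Gamma}$ is the sine of the angle between two lines. Regarding $e^{h_i}$ as radial functions, one recovers the Blaschke--Santal\'o inequality for symmetric planar bodies.

\subsection{Normalized intertwining operators}
For $\re z>0$, define
\[
\mathcal I_z\varphi(\eta)=\int_\F e^{(1-z)\Gamma(\xi,\eta)}\varphi(\xi)\,d\sigma(\xi),\qquad \cc(z)=\mathcal I_z1.
\]
The kernel is $K$-invariant, so $\cc(z)$ does not depend on $\eta$. For $\bar n\in\bar N$, write $\bar n\in Ke^{H(\bar n)}N$. Then $\Gamma(\bar n\xi_0,\eta_0)=\beta(\bar no,\bar n\xi_0)=\rho(H(\bar n))$, and \eqref{poi} gives
\[
\cc(z)=\int_{\bar N}e^{-(1+z)\rho(H(\bar n))}\,d\bar n,\qquad\cc(1)=1.
\]
This is Harish-Chandra's $\cc$-function along the line through $\rho$. By the Gindikin--Karpelevich formula \cite[Ch.~IV, Theorem 6.14]{H2}, the integral converges absolutely and is nonzero for $\re z>0$. By Schur's test, $\mathcal I_z$ is then a holomorphic family of bounded operators on $L^2(\F)$. These operators commute with $K$.

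The proof of the next lemma uses polynomial matrices of the kind introduced by Kostant \cite{Ko1}.

\begin{lem}\label{contr}
The operators $R_z=\mathcal I_z/\cc(z)$ extend to a strongly continuous family of contractions of $L^2(\F)$ on the closed half-plane $\re z\ge0$.
\end{lem}

\begin{proof}
Put $e_{z,x}=e^{(1+z)\beta(x,\cdot)}$ for $z\in\C$ and $x=go\in X$. Changing variables by $g$, we get from \eqref{poi} and \eqref{gcoc} that
\begin{equation}\label{inter}
R_ze_{z,x}=e_{-z,x}\qquad\text{for }\re z>0.
\end{equation}
Since the kernel of $R_z$ is symmetric, it follows that $\int e_{z,x}e_{-z,y}\,d\sigma=\int e_{-z,x}e_{z,y}\,d\sigma$. Both sides are entire in $z$. Taking $z=i\tau$ with $\tau\in\R$, we obtain
\begin{equation}\label{gram}
\langle e_{i\tau,x},e_{i\tau,y}\rangle_{L^2}=\langle e_{-i\tau,x},e_{-i\tau,y}\rangle_{L^2}.
\end{equation}

Let $\mathcal V\subset L^2(\F)$ be a $K$-isotypic component, and let $\Pi$ be the orthogonal projection onto it. The space $\mathcal V$ has finite dimension $m$ and consists of smooth functions. The operator $\Pi$ is a weighted integral of translations by $k\in K$, and $k$ maps $e_{z,x}$ to $e_{z,kx}$. Therefore \eqref{inter} and \eqref{gram} remain true with every $e_{z,x}$ replaced by $\Pi e_{z,x}$.

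In a fixed analytic chart, the Taylor coefficients of $x\mapsto\Pi e_{z,x}$ at $o$ are polynomials in $z$, because $\beta(o,\cdot)=0$. We claim that they span $\mathcal V$ when $z=1$. Suppose that $\varphi\in\mathcal V$ is orthogonal to all of them. By analyticity and \eqref{poi}, $\int\varphi(g\xi)\,d\sigma(\xi)=0$ for all $g\in G$. Take $g=ke^{tH_\rho}$ and let $t\to\infty$. Since $e^{tH_\rho}\xi\to\xi_0$ for almost every $\xi$, we get $\varphi(k\xi_0)=0$ for all $k\in K$. This proves the claim.

Choose $m$ Taylor coefficients which form a basis when $z=1$, and use them as the columns of a polynomial matrix $\mathcal Q(z):\C^m\to\mathcal V$. It is invertible outside a finite set. Differentiating \eqref{inter} and \eqref{gram} in $x$ and $y$, we find
\[
R_z|_{\mathcal V}=\mathcal Q(-z)\mathcal Q(z)^{-1},\qquad
\mathcal Q(i\tau)^*\mathcal Q(i\tau)=\mathcal Q(-i\tau)^*\mathcal Q(-i\tau).
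\]
Thus $R_z|_{\mathcal V}$ is a rational function of $z$, and it is unitary at all but finitely many points of $i\R$. It therefore has no pole on $i\R$ or at infinity. It has no pole in $\re z>0$ either, since $\cc(z)\ne0$ there. By the maximum principle, its norm is at most $1$ for $\re z\ge0$. Taking the orthogonal sum over all $\mathcal V$ proves the lemma.
\end{proof}

\subsection{Proof of Proposition \ref{sant}}
Let $s=\|e^{h_1}\|_{L^2}\|e^{h_2}\|_{L^2}$ and
\[
\Phi(z)=\int_\F e^{(1+z)h_2}\,R_z\big(e^{(1+z)h_1}\big)\,d\sigma.
\]
By Lemma \ref{contr}, $\Phi$ is continuous for $\re z\ge0$ and holomorphic for $\re z>0$, and
\begin{equation}\label{type}
|\Phi(z)|\le s\,e^{(\max h_1+\max h_2)\re z}.
\end{equation}
Since $R_1\varphi=\int\varphi\,d\sigma$, we have $\Phi(1)=s^2$. For real $z\ge1$, the hypothesis gives
\[
0<\Phi(z)=\frac1{\cc(z)}\iint e^{(z-1)(h_1(\xi)+h_2(\eta)-\Gamma(\xi,\eta))}e^{2h_1(\xi)+2h_2(\eta)}\,d\sigma(\xi)\,d\sigma(\eta)\le\frac{s^2}{\cc(z)}.
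\]
Fix $\varepsilon>0$. The set where $\Gamma(\cdot,\eta_0)<\varepsilon$ is a neighborhood of $\xi_0$. Hence $\cc(z)\ge c_\varepsilon e^{-\varepsilon z}$ for $z\ge1$, with $c_\varepsilon>0$.

It follows that $e^{-\varepsilon z}\Phi(z)$ is bounded on the positive real axis. By \eqref{type}, it is of exponential type and is bounded by $s$ on $i\R$. The Phragm\'en--Lindel\"of principle in each of the two quadrants shows that it is bounded in the half-plane. The same principle in the half-plane then shows that it is bounded by $s$. At $z=1$ this gives $e^{-\varepsilon}s^2\le s$. Letting $\varepsilon\to0$, we conclude that $s\le1$. \qed

\section{Decomposition into maximal flats}\label{sec4}
In this section, we prove Theorems \ref{th3} and \ref{th1}. By monotone convergence, it suffices to prove \eqref{pl} when each $f_i$ is bounded, has positive integral and vanishes outside a compact set $A_i$. We may also assume that $I_\omega=\int_{\fa^+}\omega\delta\,dH$ is finite. Let $\mu_i$ be the probability measure with density $f_i/\|f_i\|_{L^1}$.

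\subsection{Construction of the flats}
By Kantorovich duality for a continuous cost on compact sets \cite[Proposition 1.11 and Theorem 1.39]{Sa}, there are a coupling $\pi$ of $\mu_1$ and $\mu_2$ and functions $u\in C(A_1)$, $v\in C(A_2)$ such that
\begin{equation}\label{kant}
u(x)+v(y)\ge d_\rho(x,y)\ \text{ on }A_1\times A_2,\quad\text{with equality on }\supp\pi.
\end{equation}
Define continuous functions on $\F$ by
\[
h_1(\xi)=\max_{x\in A_1}\big(\beta(x,\xi)-u(x)\big),\qquad
h_2(\eta)=\max_{y\in A_2}\big(\beta(y,\eta)-v(y)\big).
\]
From \eqref{cost} and \eqref{kant} we see that, for all $x\in A_1$ and $y\in A_2$,
\begin{align}
\beta(x,\cdot)-u(x)&\le h_1\le\beta(y,\cdot)+v(y),\label{s1}\\
\beta(y,\cdot)-v(y)&\le h_2\le\beta(x,\cdot)+u(x).\label{s2}
\end{align}
If $(\xi,\eta)$ is opposite and $x$ attains the maximum defining $h_1(\xi)$, then \eqref{s2} gives
\[
h_1(\xi)+h_2(\eta)\le\beta(x,\xi)+\beta(x,\eta)\le\Gamma(\xi,\eta).
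\]
Hence Proposition \ref{sant} applies to $h_1$ and $h_2$.

Consider the compact sets
\[
Z=\{(g,H)\in G\times\fa^+:(ge^Ho,ge^{-H}o)\in\supp\pi\},\qquad E=\{g\xi_0:(g,H)\in Z\}.
\]
Every pair $(x,y)\in\supp\pi$ equals $(ge^Ho,ge^{-H}o)$ for some $(g,H)\in Z$. For any such representation, \eqref{coc} and \eqref{kant} give
\[
\beta(x,g\xi_0)-\beta(y,g\xi_0)=\beta(y,g\eta_0)-\beta(x,g\eta_0)=2\rho(H)=u(x)+v(y).
\]
Consequently,
\begin{equation}\label{touch}
\text{all terms of \eqref{s1} agree at $g\xi_0$, and all terms of \eqref{s2} agree at $g\eta_0$.}
\end{equation}
In particular, $h_1$ is differentiable at $g\xi_0$ and $h_2$ is differentiable at $g\eta_0$, with
\begin{equation}\label{dh}
dh_1(g\xi_0)=d_\xi\beta(x,g\xi_0),\qquad dh_2(g\eta_0)=d_\xi\beta(x,g\eta_0).
\end{equation}
By Lemma \ref{reg}, $dh_1$ is Lipschitz on $E$ and $h_1$ is twice differentiable almost everywhere.

Divide $E$ into finitely many Borel pieces, each relatively compact in an open set which carries a smooth section $k(\xi)\in K$, $k(\xi)\xi_0=\xi$. On each piece, Lemma \ref{flat}(i) provides a Lipschitz map $\xi\mapsto n(\xi)\in N$ such that $g_\xi=k(\xi)n(\xi)$ satisfies
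\begin{equation}\label{gxi}
d_\xi\beta(g_\xi e^ao,\xi)=dh_1(\xi)\qquad\text{for all }a\in\fa.
\end{equation}
Note that $g_\xi\xi_0=\xi$ and $\beta(g_\xi o,\xi)=0$. For $\xi\in E$ and $a\in\fa$, we set
\[
\Psi(\xi,a)=g_\xi e^ao,\qquad T\xi=g_\xi\eta_0.
\]
Thus $\Psi(\xi,\cdot)$ parametrizes the maximal flat joining $\xi$ and $T\xi$. In this flat we single out the compact sets
\begin{align*}
L_1(\xi)&=\{a\in\fa:x=\Psi(\xi,a)\in A_1\text{ and }h_1(\xi)=\beta(x,\xi)-u(x)\},\\
L_2(\xi)&=\{a\in\fa:y=\Psi(\xi,a)\in A_2\text{ and }h_1(\xi)=\beta(y,\xi)+v(y)\}.
\end{align*}

\begin{lem}\label{struct}
Let $(g,H)\in Z$ and $\xi=g\xi_0$. Then
\[
ge^Ho\in\Psi(\xi,L_1(\xi)),\qquad ge^{-H}o\in\Psi(\xi,L_2(\xi)),\qquad h_1(\xi)+h_2(T\xi)=\Gamma(\xi,T\xi).
\]
Moreover, $T$ is injective on $E$.
\end{lem}

\begin{proof}
By \eqref{dh}, \eqref{gxi} and Lemma \ref{flat}(ii), we have $g\in g_\xi e^\fa M$ and $T\xi=g\eta_0$. The displayed assertions now follow from \eqref{touch} and \eqref{gam}.

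Suppose that $(g',H')\in Z$ and $g'\eta_0=g\eta_0$. Then $g'w_0\xi_0=gw_0\xi_0$. Since $ge^Ho\in gw_0e^\fa o$, and likewise for $g'$, the second identity in \eqref{dh} allows us to apply Lemma \ref{flat}(ii) to $gw_0$ and $g'w_0$. We get $g'w_0\eta_0=gw_0\eta_0$, that is, $g'\xi_0=g\xi_0$.
\end{proof}

\subsection{Jacobians and second order conditions}
For each piece of $E$, we extend $\log n(\xi)$ to a Lipschitz map on a neighborhood of that piece. This extends $g_\xi$, $\Psi$ and $T$ to locally Lipschitz maps. We call $\xi\in E$ \emph{regular} if it is a density point of its piece, the extension is differentiable at $\xi$, and $h_1$ is twice differentiable at $\xi$. By Rademacher's theorem and Lemma \ref{reg}, almost every point of $E$ is regular.

\begin{prop}\label{jac}
For every regular $\xi\in E$, there is a symmetric positive definite operator $S=S_\xi$ on $\fn$ with the following properties.
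\begin{enumerate}[(i)]
\item $\Jac\Psi(\xi,a)=|\det(D_a-D_a^{-1}S)|$ for all $a\in\fa$.
\item $\sqrt{\det S}=e^{h_1(\xi)+h_2(T\xi)}\sqrt{\Jac T(\xi)}$.
\item $D_{a_2}^2\le S\le D_{a_1}^2$ for all $a_1\in L_1(\xi)$ and $a_2\in L_2(\xi)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $g=g_\xi$. By \eqref{poi}, the chart $V\mapsto g\chi(V)$ has Jacobian $1$ at $0$. By differentiability, there is a linear map $\mathcal L:\fn\to\fg$ such that
\[
g^{-1}g_{g\chi(V)}=\exp\big(\mathcal LV+o(|V|)\big).
\]
This element maps $\xi_0$ to $\chi(V)$. Hence, in the decomposition $\fg=\theta\fn\oplus\mathfrak m\oplus\fa\oplus\fn$, where $\mathfrak m$ is the Lie algebra of $M$, the first component of $\mathcal LV$ is $\theta V$. We define $SV$ to be its $\fn$-component.

We have $\Ad(e^{-a})\theta V=\theta D_aV$, which is identified with $-D_aV$ in $T_oX$. Therefore the map $(V,b)\mapsto e^{-a}g^{-1}\Psi(g\chi(V),a+b)$ has at $0$ the differential
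\begin{equation}\label{dpsi}
(V,b)\mapsto\big((D_a^{-1}S-D_a)V,\ b+(\mathcal LV)_\fa\big).
\end{equation}
This proves (i).

Next, $T(g\chi(V))=g\chi'(SV+o(|V|))$. By \eqref{poi} and \eqref{gam}, the Jacobian of $g$ at $\eta_0$ is $e^{-2\beta(go,T\xi)}=e^{-2\Gamma(\xi,T\xi)}$. Thus
\[
\Jac T(\xi)=|\det S|\,e^{-2\Gamma(\xi,T\xi)}.
\]
In view of Lemma \ref{struct}, this gives (ii) once we know that $S$ is positive definite.

To prove (iii), fix $a\in\fa$ and consider
\[
\varphi_a(V)=h_1(g\chi(V))-\beta(ge^ao,g\chi(V)).
\]
By \eqref{gxi}, $d\varphi_a(0)=0$. We claim that the Hessian of $\varphi_a$ at $0$ is $D_a^2-S$. Let $g\chi(V)$ belong to the same piece of $E$ as $\xi$, and put $x_V=e^{-a}g^{-1}\Psi(g\chi(V),a)$. By \eqref{gxi}, \eqref{coc} and the identity $e^{-a}\chi(U)=\chi(D_aU)$,
\[
d\varphi_a(V)=\partial_U\big|_{U=V}\,\beta(x_V,\chi(D_aU)).
\]
The smooth function $(x,U)\mapsto\partial_U\beta(x,\chi(D_aU))$ vanishes identically for $x=o$, and $x_V$ is at distance $O(|V|)$ from $o$. So we may evaluate it at $U=0$ instead of $U=V$, with an error $O(|V|^2)$. By \eqref{dpsi}, $x_V\in\exp\big((D_a^{-1}S-D_a)V+o(|V|)\big)e^\fa o$. Lemma \ref{flat} now yields
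\[
d\varphi_a(V)=-\big((D_a^{-1}S-D_a)V,\,D_a\,\cdot\,\big)+o(|V|)=\big((D_a^2-S)V,\,\cdot\,\big)+o(|V|).
\]
Since $\xi$ is a density point of its piece and $h_1$ is twice differentiable at $\xi$, the claim follows. In particular, $S$ is symmetric.

By \eqref{s1}, $\varphi_a$ has a minimum at $0$ if $a\in L_1(\xi)$, and a maximum at $0$ if $a\in L_2(\xi)$. This proves (iii). Finally, $L_2(\xi)$ is nonempty by Lemma \ref{struct}, so $S$ is positive definite.
\end{proof}

\subsection{Proof of Theorems \ref{th3} and \ref{th1}}\label{pf}
We use the Euclidean Pr\'ekopa--Leindler inequality (see \cite{G}). Its equality case, due to Dubuc \cite{D}, will be needed in Section \ref{sec5}.

\begin{lem}\label{dub}
Let $F_1,F_2,F$ be nonnegative integrable functions on $\fa$ such that $F_1(a)F_2(a')\le F(\frac{a+a'}2)^2$ for all $a,a'$. Then $\int F_1\int F_2\le(\int F)^2$. If both sides are equal and positive, then there are $\lambda>0$ and $b\in\fa$ such that $F_1=\lambda F(\cdot-b)$ and $F_2=\lambda^{-1}F(\cdot+b)$ almost everywhere.
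\end{lem}

For regular $\xi\in E$ and $i=1,2$, put
\[
p_i(\xi,a)=\mathbf 1_{L_i(\xi)}(a)\,f_i(\Psi(\xi,a))\Jac\Psi(\xi,a),\qquad q_i(\xi)=\int_\fa p_i(\xi,a)\,da.
\]
We first bound $q_1q_2$ from below in the mean. The compact set $Z$ maps continuously onto $\supp\pi$, so $\pi$ is the image of a probability measure on $Z$. Let $\gamma$ be the image of that measure under $(g,H)\mapsto g\xi_0$. For every Borel set $B\subset E$, Lemma \ref{struct} and the area formula give
\[
\gamma(B)\le\mu_i\big(\{\Psi(\xi,a):\xi\in B,\ a\in L_i(\xi)\}\big)\le\frac1{\|f_i\|_{L^1}}\int_Bq_i\,d\sigma.
\]
Thus $\gamma$ has a density which is at most $q_i/\|f_i\|_{L^1}$ for both $i=1$ and $i=2$. Since $\gamma(E)=1$, we get
\begin{equation}\label{low}
\big(\|f_1\|_{L^1}\|f_2\|_{L^1}\big)^{1/2}\le\int_E\sqrt{q_1q_2}\,d\sigma.
\end{equation}

We next bound $q_1q_2$ from above on each flat. Let $\xi$ be regular, $a_i\in L_i(\xi)$ and $H=\frac12(a_1-a_2)$. Proposition \ref{jac}(iii) shows that $H\in\fa^+$, so that $\kappa(\Psi(\xi,a_2),\Psi(\xi,a_1))=2H$. By \eqref{hyp}, Proposition \ref{jac} and Lemma \ref{det},
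\[
p_1(\xi,a_1)\,p_2(\xi,a_2)\le\det S_\xi\ \omega(H)^2\,\delta(H)^2.
\]
Hence Lemma \ref{dub} applies to
\begin{equation}\label{FFF}
F_1(a)=p_1(\xi,a),\qquad F_2(a)=p_2(\xi,-a),\qquad F=\sqrt{\det S_\xi}\ \omega\,\delta\,\mathbf 1_{\fa^+},
\end{equation}
and it gives
\begin{equation}\label{up}
\sqrt{q_1(\xi)q_2(\xi)}\le I_\omega\sqrt{\det S_\xi}.
\end{equation}

Finally, we use Proposition \ref{jac}(ii), the Cauchy--Schwarz inequality, the area formula for the injective map $T$, and Proposition \ref{sant}. They yield
\begin{equation}\label{tot}
\int_E\sqrt{\det S_\xi}\,d\sigma\le\Big(\int_Ee^{2h_1}\,d\sigma\Big)^{1/2}\Big(\int_{T(E)}e^{2h_2}\,d\sigma\Big)^{1/2}\le1.
\end{equation}
Combining \eqref{low}, \eqref{up} and \eqref{tot} with \eqref{polar}, we obtain \eqref{pl}.

Now let $\omega$ be $W$-invariant and log-concave. By \eqref{tri},
\[
\omega\big(\tfrac12\kappa(y,x)\big)^2\ge\omega\big(\tfrac12(\kappa(y,o)+\kappa(o,x))\big)^2\ge\omega(\kappa(o,x))\,\omega(\kappa(y,o)).
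\]
The geodesic symmetry at $o$ exchanges the functions $\omega(\kappa(o,\cdot))$ and $\omega(\kappa(\cdot,o))$, so they have the same integral. This completes the proof of Theorem \ref{th3}.

Inequality \eqref{main} is the case where $f_i=\mathbf 1_{A_i}$ and $\omega$ is the indicator function of $\frac12\kappa(A_2,A_1)$. If $C$ is a $W$-invariant convex body, then \eqref{tri} and the identity $\kappa(e^{-H}o,e^Ho)=2H$ for $H\in\fa^+$ show that
\begin{equation}\label{conv}
\tfrac12\kappa(X_{-C},X_C)=C\cap\fa^+.
\end{equation}
Since $|X_{-C}|=|X_C|=|X_{C\cap\fa^+}|$, equality holds in \eqref{main} for these sets. \qed

\section{Classification of extremal sets}\label{sec5}
In this section, we determine when the preceding argument loses nothing, and we apply the result to product sets.

\subsection{Proof of Theorem \ref{th4}}
Let $\Delta=C\cap\fa^+$. The inequality follows from Theorem \ref{th1}, and the sets $A_1=A_2=gX_C$ are admissible by \eqref{conv}.

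Assume that $|A_1||A_2|=|X_C|^2$. We carry out the construction of Section \ref{sec4} with $f_i=\mathbf 1_{A_i}$ and $\omega=\mathbf 1_\Delta$. Equality must hold throughout \eqref{tot}, which by Proposition \ref{sant} forces $\sigma(E)=1$. Equality must also hold in \eqref{up} for all $\xi$ in a set $E'$ of regular points with $\sigma(E')=1$.

Let $\xi\in E'$. The function $F$ in \eqref{FFF} is positive in the interior of the convex body $\Delta$, and the sets $L_i(\xi)$ are closed. By Lemma \ref{dub}, there is $b_\xi\in\fa$ such that
\begin{equation}\label{sect}
b_\xi+\Delta\subset L_1(\xi),\qquad b_\xi-\Delta\subset L_2(\xi).
\end{equation}

We claim that the point $o_\xi=\Psi(\xi,b_\xi)$ does not depend on $\xi\in E'$. Since $0\in\Delta$, we have $b_\xi\in L_1(\xi)\cap L_2(\xi)$. Hence $o_\xi\in A_1\cap A_2$ and $u(o_\xi)+v(o_\xi)=0$. Then \eqref{s1} with $x=y=o_\xi$ shows that
\[
h_1=\beta(o_\xi,\cdot)-u(o_\xi)\quad\text{on all of }\F.
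\]
So for $\xi,\xi'\in E'$, the difference $\beta(o_\xi,\cdot)-\beta(o_{\xi'},\cdot)$ is constant. It is zero, because $\int e^{2\beta(x,\cdot)}d\sigma=1$ for every $x$. By \eqref{cost}, $o_\xi=e^Yo_{\xi'}$ for some $Y\in\fz$. If $Y\ne0$, then $Y/\|Y\|\in\Delta$, and \eqref{sect} gives
\[
x=e^{Y/\|Y\|}o_\xi\in A_1,\qquad y=e^{-Y/\|Y\|}o_{\xi'}\in A_2.
\]
But then $\|\kappa(y,x)\|=2+\|Y\|$, contrary to the hypothesis. This proves the claim.

Write $o_\xi=go$. Then $g_\xi e^{b_\xi}=gk_\xi$, where $k_\xi\in K$ and $k_\xi\xi_0=g^{-1}\xi$. By \eqref{sect},
\[
gk_\xi e^{\Delta}o\subset A_1,\qquad gk_\xi e^{-\Delta}o\subset A_2.
\]
The cosets $k_\xi M$ with $\xi\in E'$ are dense in $K/M$, and $W\Delta=C=-C$. Therefore both $A_1$ and $A_2$ contain $gX_C$. A point $gke^Ho$ with $\|H\|>1$ has distance $\|H\|+1>2$ from the point $gke^{-H/\|H\|}o$ of $gX_C$, so it belongs to neither set. Thus $A_1=A_2=gX_C$. \qed

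\subsection{Proof of Theorem \ref{th2}}
The function $\Lambda$ is convex, even and $W$-invariant, it vanishes at $0$, and it is proper because $d=0$. Hence $C_t$ is the unit ball of a $W$-invariant norm. Put
\[
A_1=Qo,\qquad A_2=P^{-1}o,\qquad\Delta=\tfrac12\kappa(A_2,A_1),\qquad\Delta_t=C_t\cap\fa^+.
\]
Then $KPQK=Ke^{2\Delta}K$. For $P=Q=G_t$ we have $\Delta=\Delta_t$ by \eqref{conv}, and so $G_tG_t=Ke^{2C_t}K$. In particular, the sets $P=G_tg^{-1}$ and $Q=gG_t$ give equality in \eqref{prod}.

From \eqref{polar}, $\sinh2s=2\sinh s\cosh s$ and $n=\dim\fa+\sum m_\alpha$, we get
\begin{equation}\label{double}
|KPQK|=2^n\int_\Delta e^\Lambda\delta\,dH,\qquad|G_tG_t|=2^n\int_{\Delta_t}e^\Lambda\delta\,dH.
\end{equation}
Since $G$ is unimodular, $|A_1|\ge|Q|$ and $|A_2|\ge|P|$. Thus Theorem \ref{th1} gives
\begin{equation}\label{vol}
\int_\Delta\delta\,dH\ge\big(|A_1||A_2|\big)^{1/2}\ge\big(|P||Q|\big)^{1/2}=\int_{\Delta_t}\delta\,dH.
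\end{equation}
It follows that
\[
2^{-n}\big(|KPQK|-|G_tG_t|\big)\ge\int_{\fa^+}(\mathbf 1_\Delta-\mathbf 1_{\Delta_t})(e^\Lambda-e^t)\,\delta\,dH
=\int_{\Delta\triangle\Delta_t}|e^\Lambda-e^t|\,\delta\,dH\ge0.
\]
This is \eqref{prod}.

Suppose that equality holds. Then $\Delta\triangle\Delta_t$ is a null set, and \eqref{vol} shows that $|A_1|=|Q|$ and $|A_2|=|P|$. Let $A_i'$ be the support of the volume restricted to $A_i$. We claim that $\frac12\kappa(A_2',A_1')\subset\Delta_t$. Otherwise, by continuity of $\kappa$, there would be compact sets $B_i\subset A_i'$ of positive volume with $\frac12\kappa(B_2,B_1)\subset\Delta\setminus\Delta_t$. Since the last set is null, this contradicts Theorem \ref{th1}.

By the claim and Theorem \ref{th4}, $A_1'=A_2'=gX_{C_t}$ for some $g\in G$. If there were a point $x\in A_1\setminus gX_{C_t}$, then, as at the end of the previous proof, $\frac12\kappa(y,x)\notin C_t$ for all $y$ in a nonempty open subset of $gX_{C_t}$. By \eqref{polar}, $\Delta\setminus\Delta_t$ would then have positive measure. Hence $A_1=gX_{C_t}$, and in the same way $A_2=gX_{C_t}$.

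It follows that $Q$ and $P^{-1}$ are closed subsets of $gG_t$ of full measure. Since $G_t$ is the closure of its interior, $Q=P^{-1}=gG_t$. \qed

\appendix
\section{A determinant inequality}\label{appA}
Here we compare the Jacobians at two points of a flat with the Jacobian $\delta$ of polar coordinates.

\begin{lem}\label{det}
Let $a_1,a_2\in\fa$, and let $S$ be a symmetric operator on $\fn$ with $D_{a_2}^2\le S\le D_{a_1}^2$. Put $J(a)=|\det(D_a-D_a^{-1}S)|$. Then
\[
J(a_1)J(a_2)\le\det S\ \delta\Big(\frac{a_1-a_2}2\Big)^2.
\]
\end{lem}

\begin{proof}
Let $b=\frac12(a_1+a_2)$, $H=\frac12(a_1-a_2)$, $D=D_H$ and $S_0=D_b^{-1}SD_b^{-1}$. Then $D^{-2}\le S_0\le D^2$, so both $D^2-S_0$ and $D^2-S_0^{-1}$ are positive semidefinite. Using $S_0-D^{-2}=S_0(D^2-S_0^{-1})D^{-2}$, we compute
\[
J(a_1)=\frac{\det D_b}{\det D}\det(D^2-S_0),\qquad
J(a_2)=\frac{\det D_b\det S_0}{\det D}\det(D^2-S_0^{-1}).
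\]
The determinant is log-concave and monotone on positive semidefinite operators, and $S_0+S_0^{-1}\ge2I$. Hence
\[
\det(D^2-S_0)\det(D^2-S_0^{-1})\le\det\Big(D^2-\frac{S_0+S_0^{-1}}2\Big)^2\le\det(D^2-I)^2.
\]
The lemma follows, since $(\det D_b)^2\det S_0=\det S$ and $\det(D^2-I)=\delta(H)\det D$.
\end{proof}

\section{Regularity of the boundary potential}\label{appB}
We record a standard argument from optimal transport and weak KAM theory. A function $h$ is called \emph{twice differentiable} at a point if, in a chart centered there, it is differentiable at $0$ and there is a symmetric operator $B$ such that
\[
h(V)=h(0)+dh(0)V+\tfrac12(BV,V)+o(|V|^2),\qquad dh(V)=dh(0)+(BV,\cdot)+o(|V|).
\]
The second expansion is required at the points where $dh$ exists. This notion does not depend on the chart.

\begin{lem}\label{reg}
The function $h_1$ of Section \ref{sec4} is twice differentiable almost everywhere, and $dh_1$ is Lipschitz on $E$.
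\end{lem}

\begin{proof}
We work in a coordinate ball. The functions $\beta(x,\cdot)$ with $x\in A_1\cup A_2$ have uniformly bounded second derivatives there. Hence $h_1$ is semiconvex, and the first assertion is Alexandrov's theorem \cite[Theorem 14.25]{V}.

By \eqref{s1} and \eqref{touch}, there is a constant $c$ such that
\[
|h_1(\zeta)-h_1(\xi)-dh_1(\xi)(\zeta-\xi)|\le c\,|\zeta-\xi|^2
\]
for all $\xi\in E$ and all $\zeta$ in the ball. Let $\xi,\xi'\in E$ be close points of a smaller ball, and let $|V|=|\xi-\xi'|$. We apply the estimate to the pairs $(\xi,\xi')$, $(\xi,\xi'+V)$ and $(\xi',\xi'+V)$ and obtain
\[
|(dh_1(\xi)-dh_1(\xi'))V|\le6c\,|V|^2.
\]
Thus $|dh_1(\xi)-dh_1(\xi')|\le6c\,|\xi-\xi'|$. Since $E$ is compact, the second assertion follows.
\end{proof}

\begin{thebibliography}{00}

\bibitem{BP}
W. Barthel, H. Pabel, Das isodiametrische Problem der Minkowski-Geometrie, Results Math. {\bf 12} (1987), 252--267.

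\bibitem{BK}
G. Bianchi, M. Kelly, A Fourier analytic proof of the Blaschke--Santal\'o inequality, Proc. Amer. Math. Soc. {\bf 143} (2015), 4901--4912.

\bibitem{BS1}
K. J. B\"or\"oczky, \'A. Sagmeister, The isodiametric problem on the sphere and in the hyperbolic space, Acta Math. Hungar. {\bf 160} (2020), 13--32.

\bibitem{BS2}
K. J. B\"or\"oczky, \'A. Sagmeister, Stability of the isodiametric problem on the sphere and in the hyperbolic space, arXiv:2207.03043.

\bibitem{C}
D. Cordero-Erausquin, Santal\'o's inequality on $\C^n$ by complex interpolation, C. R. Math. Acad. Sci. Paris {\bf 334} (2002), 767--772.

\bibitem{CMS}
D. Cordero-Erausquin, R. J. McCann, M. Schmuckenschl\"ager, A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb, Invent. Math. {\bf 146} (2001), 219--257.

\bibitem{D}
S. Dubuc, Crit\`eres de convexit\'e et in\'egalit\'es int\'egrales, Ann. Inst. Fourier (Grenoble) {\bf 27} (1977), 135--165.

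\bibitem{G}
R. J. Gardner, The Brunn--Minkowski inequality, Bull. Amer. Math. Soc. {\bf 39} (2002), 355--405.

\bibitem{H1}
S. Helgason, Differential Geometry, Lie Groups, and Symmetric Spaces, Academic Press, 1978.

\bibitem{H2}
S. Helgason, Groups and Geometric Analysis, Academic Press, 1984.

\bibitem{H3}
S. Helgason, Geometric Analysis on Symmetric Spaces, second edition, American Mathematical Society, 2008.

\bibitem{HM}
R. Henstock, A. M. Macbeath, On the measure of sum-sets. I. The theorems of Brunn, Minkowski, and Lusternik, Proc. London Math. Soc. (3) {\bf 3} (1953), 182--194.

\bibitem{JTZ}
Y. Jing, C.-M. Tran, R. Zhang, A nonabelian Brunn--Minkowski inequality, Geom. Funct. Anal. {\bf 33} (2023), 1048--1100.

\bibitem{Ka}
D. Kalaj, The Gromov--Ros conjecture for rank-one symmetric spaces of noncompact type, arXiv:2607.20055.

\bibitem{KL}
M. Kapovich, B. Leeb, Finsler bordifications of symmetric and certain locally symmetric spaces, Geom. Topol. {\bf 22} (2018), 2533--2646.

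\bibitem{KLM}
M. Kapovich, B. Leeb, J. Millson, Convex functions on symmetric spaces, side lengths of polygons and the stability inequalities for weighted configurations at infinity, J. Differential Geom. {\bf 81} (2009), 297--354.

\bibitem{Ke}
J. H. B. Kemperman, On products of sets in a locally compact group, Fund. Math. {\bf 56} (1964), 51--68.

\bibitem{Kl}
B. Klartag, Needle decompositions in Riemannian geometry, Mem. Amer. Math. Soc. {\bf 249} (2017), no. 1180.

\bibitem{KS}
A. W. Knapp, E. M. Stein, Intertwining operators for semisimple groups, Ann. of Math. (2) {\bf 93} (1971), 489--578.

\bibitem{Ko1}
B. Kostant, On the existence and irreducibility of certain series of representations, Bull. Amer. Math. Soc. {\bf 75} (1969), 627--642.

\bibitem{Ko2}
B. Kostant, On convexity, the Weyl group and the Iwasawa decomposition, Ann. Sci. \'Ecole Norm. Sup. (4) {\bf 6} (1973), 413--455.

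\bibitem{M}
M. McCrudden, On the Brunn--Minkowski coefficient of a locally compact unimodular group, Proc. Cambridge Philos. Soc. {\bf 65} (1969), 33--45.

\bibitem{P}
P. Planche, Structures de Finsler invariantes sur les espaces sym\'etriques, C. R. Acad. Sci. Paris S\'er. I Math. {\bf 321} (1995), 1455--1458.

\bibitem{R}
S. Rigot, Isodiametric inequality in Carnot groups, Ann. Acad. Sci. Fenn. Math. {\bf 36} (2011), 245--260.

\bibitem{Sa}
F. Santambrogio, Optimal Transport for Applied Mathematicians, Birkh\"auser, 2015.

\bibitem{Sc}
E. Schmidt, Die Brunn--Minkowskische Ungleichung und ihr Spiegelbild sowie die isoperimetrische Eigenschaft der Kugel in der euklidischen und nichteuklidischen Geometrie. I, II, Math. Nachr. {\bf 1} (1948), 81--157; {\bf 2} (1949), 171--244.

\bibitem{St}
E. M. Stein, Interpolation of linear operators, Trans. Amer. Math. Soc. {\bf 83} (1956), 482--492.

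\bibitem{V}
C. Villani, Optimal Transport: Old and New, Springer, 2009.

\end{thebibliography}
\end{document}
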